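# The shortest geodesic with at least $k$ self-intersections has exactly $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every orientable hyperbolic surface, and for every $k\ge1$, a shortest closed geodesic with at least $k$ self-intersections has exactly $k$. This solves a problem of Basmajian and Buser. It follows from a statement that is uniform in the metric: for every curve with $N\ge 2$ self-intersections, there is a curve with $N-1$ self-intersections that is shorter in all hyperbolic metrics.

## 1. Introduction

Surfaces are orientable and closed geodesics are primitive. The self-intersection number $i(\gamma)$ is counted with multiplicity. For a hyperbolic surface $X$, let $I_k(X)$ be the largest self-intersection number of a geodesic that is shortest among those with at least $k$ self-intersections. The problem of Basmajian and Buser is to determine $I_k(X)$. The following was known.

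- Buser [3] proved $I_1(X)=1$. Basmajian [2] bounded $I_k(X)$ in terms of $k$ and the topology.
- Erlandsson and Parlier [5] proved a universal linear bound. They conjectured that $I_k(X)/k\to1$, and expected $I_k(X)-k$ to be unbounded for compact $X$.
- Vo [9] proved $I_k(X)=k$ for $k\geq K(X)$ when $X$ has finite type and a cusp.
- Arenas and Neumann-Coto [1] solved the analogous problem for arcs with fixed endpoints, and obtained partial results for closed curves.
- The best general bound, due to Chen [4], is $I_k(X)\le128k+O(k^{3/4})$.

**Theorem A.** *Let $\Sigma$ be an orientable surface with non-abelian fundamental group, and let $\gamma$ be a primitive free homotopy class with $i(\gamma)=N\ge2$. There is a primitive class $\gamma'$ with $i(\gamma')=N-1$ such that $\ell_X(\gamma')<\ell_X(\gamma)$ for every complete hyperbolic metric $X$ on $\Sigma$. If $\Sigma$ is closed, the inequality holds for every Riemannian metric.*

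**Corollary B.** *On every orientable complete hyperbolic surface and for every $k\ge1$, every shortest closed geodesic with at least $k$ self-intersections has exactly $k$. The same holds for shortest primitive homotopy classes on closed orientable Riemannian surfaces of genus at least two.*

Thus the conjecture of [5] is true, and the expectation stated there is false. On a surface of finite type, the minimal length of a geodesic with exactly $k$ self-intersections is strictly increasing in $k\geq 1$, as conjectured by Chas (see [8]).

Corollary B was announced in Parlier's preprint [8]. The argument there claims that smoothing a crossing of extremal angle gives a primitive curve with one fewer self-intersection. It omits the case of a quadrilateral with two *adjacent* smoothed corners, and the claim fails. For example, on a pair of pants with boundary classes $b,c,bc$, the curve $b^2c^2$ has two crossings, and its connected smoothings are $b^2$ and $c^2$. The later paper [4] treats even the asymptotic conjecture as open. We borrow from [8] the comparison of angles by Gauss–Bonnet. Most of our work concerns the omitted quadrilaterals, which we call blocks.

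The idea is to smooth only crossings that belong to a largest family of pairwise crossing lifts. If a suitable such crossing is unblocked, a smoothing works (§3). Otherwise the lifts contain a rigid configuration (§4), and a different construction applies (§5).

## 2. Cliques, cells and blocks

Represent $\gamma$ by a geodesic for an auxiliary hyperbolic metric. Let $\Sigma_0$ be a regular neighbourhood of $\gamma$ together with its complementary discs, and let $\Gamma=\pi_1\Sigma_0$ act on $\mathbb H$. Primitivity and self-intersection numbers are the same in $\Sigma_0$ as in $\Sigma$, so we work in $\mathbb H/\Gamma$.

Orient $\gamma$ and call its oriented lifts *lines*. We use these standard facts.

- The lines are locally finite, have connected union, and form one $\Gamma$-orbit.
- Distinct lines have no common endpoint, and only finitely many lines cross two given lines.
- No nontrivial element of $\Gamma$ preserves an unordered pair of distinct lines.

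Pairwise disjoint lines crossing a line $A$ are ordered along $A$. The words *earlier* and *later* refer to this order.

A *strip* is a pair of disjoint lines, its *sides*, not separated by a third line. It is *antiparallel* if it lies on the left of both sides or on the right of both, and *parallel* otherwise.

If $P$ and $Q$ cross, let $\varphi(P,Q)\in(0,\pi)$ be the angle between their oriented tangents. It takes finitely many values. The *arcs* of $(P,Q)$ are the two arcs of $\partial\mathbb H$ running counterclockwise from an endpoint of $P$ to the next endpoint of $Q$. A line *splits* $(P,Q)$ if it has an endpoint in each arc. The pair is *reversing* if $Q$ crosses $P$ from left to right. Equivalently, each of its arcs joins an initial endpoint and a terminal endpoint.

Let $n\geq 2$ be the largest number of pairwise crossing lines. A *clique* is a set of exactly $n$ pairwise crossing lines. Their endpoints occur counterclockwise in an order $A_1,\dots,A_n,A_1,\dots,A_n$. The $n$ pairs $(A_i,A_{i+1})$, with indices modulo $n$, are the *cells* of the clique. If $(P,Q)$ is a cell of some clique, then $Q$ is a *successor* of $P$ and $P$ is a *predecessor* of $Q$. A *chain over $A$* is a sequence $(R_1,\dots,R_{n-1})$ such that $A,R_1,\dots,R_{n-1}$ is a clique in cyclic order.

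**Lemma 1.**

(a) *No line splits a cell.*

(b) *However its lines are oriented, a clique has an odd number of reversing cells. Consecutive entries of a chain over $A$ form a reversing cell exactly when they cross $A$ in opposite directions.*

(c) *The $i$-th entries of two chains over $A$ are equal or disjoint. Choosing the earlier entry for every $i$ gives a chain, as does choosing the later entry for every $i$.*

(d) *Given a cell $(P,Q)$ and a side of $P$, there is at most one strip $\{P,B\}$ on that side such that $(B,Q)$ is a cell. The analogous statement holds for $Q$.*

*Proof.* A line splitting a cell would cross every line of the clique. This gives (a). The boundary arc from the initial to the terminal point of a line in a clique contains one arc of each cell. This gives (b).

For (c), record a line crossing $A$ by its left and right endpoints $(s,t)$, both ordered in the direction of $A$. Chains are the sequences of length $n-1$ with $s$ decreasing and $t$ increasing. If two $i$-th entries crossed, splicing would give a longer such sequence. Coordinatewise minima and maxima preserve monotonicity.

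By (c), the predecessors of $Q$ are pairwise disjoint, which gives (d). ∎

Let $(P,Q)$ be a reversing cell and let $gP=Q$. Since $P$ crosses $gP$, both its endpoints lie in one component of $\partial\mathbb H\setminus\operatorname{Fix}(g)$. Identify this component with $\mathbb R$ so that $g$ is translation by $\pm1$ and $P=[0,w]$ runs from $0$ to $w$. Then $1<w<2$, because $g^{-1}P$ would split $(P,Q)$ if $w>2$. In particular, **$g^{-1}P$ is disjoint from $Q$**.

The possible lines $g^{-1}P$ form one orbit under the stabilizer of $P$. We call $g$ the *left holonomy* of the cell if $g^{-1}P$ is the last of them before $Q$, and the *right holonomy* if it is the first after $Q$. These correspond to the two loops into which the crossing cuts $\gamma$.

A *left block* of $(P,Q)$ is a line $B$, disjoint from $P$ and on its left, that crosses $Q$ and $g^{-1}P$, where $g$ is the left holonomy. A *right block* is defined by replacing left with right throughout. In both cases, in the coordinates above,
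$$B=[p,q],\qquad 0<p<w-1<1<q<w. \tag{1}$$
So $P$ separates $B$ from $\operatorname{Fix}(g)$. The line $gB$ plays the same role for $Q$ as $B$ does for $P$.

A line separating $P$ from a block is again a block. We therefore choose blocks so that $\{P,B\}$ is a strip. Such a block is *terminal* if $B$ and $gB$ are disjoint.

Reversing $\gamma$ exchanges left and right. Reversing the orientation of the surface does so too, and also reverses the order in each cell. We use both symmetries freely.

**Lemma 2.** *Let $B$ be a block of $(P,Q)$ with holonomy $g$.*

(a) *Every line $R$ crossing $P$ and $Q$ crosses $B$ and $gB$. Along $R$, the line $B$ is earlier than $P$ exactly when $gB$ is later than $Q$. In any clique with cell $(P,Q)$ we may replace $P$ by $B$, or $Q$ by $gB$. If the block is not terminal, we may do both.*

(b) *If the block is not terminal, then $(B,gB)$ is a reversing cell of larger angle, and it has no block on the side of $B$ containing $P$.*

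(c) *If $\{P,B\}$ is parallel, then $(B,Q)$ and $(P,gB)$ are reversing cells, and one of them has larger angle than $(P,Q)$.*

*Proof.* Assume the block is on the left, so $Q=[1,w+1]$.

(a) Since $R$ does not split $(P,Q)$, its endpoints lie in $(0,1)$ and $(w,w+1)$. It splits neither $(g^{-1}P,P)$ nor $(Q,gQ)$, so they lie in $(w-1,1)$ and $(w,2)$. The assertions follow from (1).

(b) The cell is reversing because the strips $\{P,B\}$ and $\{Q,gB\}$ are both parallel or both antiparallel. In $\mathbb H/\langle g\rangle$, the loops of $P$ and $B$ bound an annulus. By Gauss–Bonnet its area is $\varphi(B,gB)-\varphi(P,Q)$.

Suppose $(B,gB)$ has a block on the side of $P$, with holonomy $f$. By Lemma 1(d), this block is $P$ and $fP=Q$. Hence $f=g$. But $B$ does not separate $P$ from $\operatorname{Fix}(g)$.

(c) Gauss–Bonnet for the quadrilateral bounded by $P,Q,B,g^{-1}P$ gives $2\varphi(P,Q)<\varphi(B,Q)+\varphi(P,gB)$. ∎

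## 3. An unblocked cell gives a smoothing

At a crossing, the *source sector* is bounded by the two outgoing rays and the *sink sector* by the two incoming rays. For a reversing cell, Lemma 1(a) gives:

> $(*)$ No third line meets both rays of the source sector, or both rays of the sink sector.

**Lemma 3.** *Let $(P,Q)$ be a reversing cell and $h\in\Gamma$. Suppose that $P\cap hP=Q\cap hQ=\emptyset$, and that these four lines bound a quadrilateral whose sides are oriented from $P\cap Q$ towards $hP\cap hQ$. Then $(P,hQ)$ and $(P,h^{-1}Q)$ are reversing cells, and one of them has larger angle than $(P,Q)$.*

*Proof.* Both pairs are reversing, and Gauss–Bonnet gives $2\varphi(P,Q)<\varphi(P,hQ)+\varphi(hP,Q)$. It remains to show that they are cells.

Take a clique $A_1=Q,A_2,\dots,A_n=P$, with endpoints lifted to $\mathbb R$ as
$$x_1<\dots<x_n<y_1<\dots<y_n<x_1+2\pi .$$
The element $h$ maps the right half-plane of $P$ and the left half-plane of $Q$ strictly into themselves. So it has one fixed point in $(x_1,x_n)$ and one in $(y_1,y_n)$, and we may assume the first is attracting. Lift $h$ to $\mathbb R$ with fixed points. The crossing hypotheses give
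$$\max(x_n,hx_n)<\min(y_1,hy_1),\qquad \max(y_n,hy_n)<\min(x_1,hx_1)+2\pi .$$

If $h$ increased both $x_i$ and $y_i$, then $A_1,\dots,A_i,hA_i,\dots,hA_n$ would be $n+1$ pairwise crossing lines. Likewise $h$ cannot decrease both. If it fixes one, it fixes both.

Let $i$ be the last index with $hx_i>x_i$. Then $hy_i<y_i$, $hx_{i+1}\le x_{i+1}$ and $hy_{i+1}\ge y_{i+1}$. Hence both $A_1,\dots,A_i,hA_{i+1},\dots,hA_n$ and $hA_1,\dots,hA_i,A_{i+1},\dots,A_n$ are cliques. They have the cells $(hP,Q)$ and $(P,hQ)$. ∎

We use the following theorem of Hass and Scott [7, Theorem 4.2]. If a closed curve in general position on an orientable surface has excess self-intersection, then it has a singular monogon or a singular bigon. A singular monogon is a subarc forming a null-homotopic loop. A singular bigon is a pair of *disjoint* subarcs of the parameter circle that together form a null-homotopic loop.

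**Proposition 4.** *If some reversing cell has no block, then smoothing one crossing of $\gamma$ gives a primitive curve with self-intersection number $N-1$.*

*Proof.* Among reversing cells without a block, choose $(P,Q)$ of largest angle. Perturb $\gamma$ slightly to remove multiple points. Its lifts still cross pairwise at most once, and $(*)$ persists.

The crossing $P\cap Q$ cuts $\gamma$ into loops $u,v$, where $u$ leaves along $Q$ and returns along $P$. The smoothing $\gamma'=uv^{-1}$ has $N-1$ double points. It has two *corners*, in the source and sink sectors, and it turns left at both.

*Monogons and bigons with at most two corners.* Consider those formed in $\mathbb H$ by lifts of $\gamma'$.

A monogon needs two corners. It would then make $Q$ cross $g^{-1}P$ for one of the holonomies $g$, which is impossible.

A bigon needs a corner, and exactly one corner is excluded by $(*)$. Suppose two corners lie on the same side. Up to translation, the other side lies on a line $B$ meeting $Q$ and $g^{-1}P$ on the side of $P$ where a block would lie. The two corner sectors have rays on $P$ that together cover $P$. So $B$ is disjoint from $P$ by $(*)$. Then $B$ is a block, contrary to our choice.

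There remains a bigon with vertices $x,y$ and corners $c,c'$, one on each side. We claim that the lines containing $c'x$ and $cy$ are disjoint. Otherwise, by $(*)$, they meet on the extensions of these segments beyond $c'$ and $c$. Then $c'$ and $y$ lie on opposite sides of the line containing $cx$. That line therefore meets both rays at $c'$, contradicting $(*)$. Likewise the lines containing $cx$ and $c'y$ are disjoint.

So the bigon is the quadrilateral bounded by two pairs of disjoint lines. In particular, its two sides, traversed from $x$ to $y$, turn in opposite directions.

*Minimality.* Suppose $\gamma'$ has excess self-intersection. Then it has a singular bigon, which must be of the last kind, with one source corner and one sink corner. This is the configuration of Lemma 3. We show that the cells $(P,h^{\pm1}Q)$ have no block, contradicting the choice of $(P,Q)$. By symmetry it suffices to consider left blocks.

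Let $g$ be the left holonomy of $(P,Q)$. The sides of the bigon are disjoint subarcs of $\gamma'$. So the lines
$$g^{-1}h^{-1}P,\quad g^{-1}P,\quad g^{-1}hP,\quad h^{-1}Q,\quad Q,\quad hQ$$
cross $P$ in this order, and $(P,h^{\pm1}Q)$ has left holonomy $h^{\pm1}g$. Consecutive lines in the list are disjoint. A left block of $(P,hQ)$ would thus block $(P,Q)$.

Suppose $B$ is a left block of $(P,h^{-1}Q)$. Both $B$ and $h^{-1}P$ are predecessors of $h^{-1}Q$ on the left of $P$. Since $\{P,B\}$ is a strip, $B$ equals $h^{-1}P$ or separates it from $P$. As $h^{-1}P$ crosses $Q$, so does $B$. Similarly, $B$ and $g^{-1}hQ$ are successors of $g^{-1}hP$ on the left of $P$, so $B$ crosses $g^{-1}P$. Again $B$ blocks $(P,Q)$.

Thus $\gamma'$ has no singular monogon or bigon, and $i(\gamma')=N-1$.

*Primitivity.* Suppose $\gamma'$ is homotopic to $\delta^j$ with $j\ge2$. Its closed lift to the annulus $\mathbb H/\langle\delta\rangle$ has no singular monogon or bigon, so it has $j-1$ double points. In the $j$-fold cover of the annulus we obtain $j$ curves with $j(j-1)$ double points in total.

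Any two of these curves cross at least twice, since they differ by a finite-order map preserving the ends of the annulus. So they are simple and cross pairwise exactly twice. Two of them bound two bigons with four corners in total. One bigon has at most two corners, and both its sides are oriented from one vertex to the other. Since all corners turn left, this was excluded above. ∎

## 4. The rigid configuration

In §§4–5 we assume:

> **(H)** Every reversing cell has a block.

A *chain across* a strip is a chain over one side whose entries all cross the other side. It is then a chain over both sides. If such chains exist, there are finitely many. By Lemma 1(c) there is then a first one and a last one, for either direction along the strip. A chain is *coherent* if all its entries cross the strip in the same direction.

**Lemma 5.** *The first and last chains across a strip are coherent.*

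*Proof.* An incoherent chain contains a reversing cell. By (H) and Lemma 2(a), one line of this cell can be replaced by an earlier line, and the other by a later line. Both new lines cross both sides of the strip. ∎

**Lemma 6.** *Let $B$ be a terminal left block of $(P,Q)$ with holonomy $g$. Let $F^-$ and $F^+$ be the first and last chains across $\{P,B\}$ in the direction of $P$. Then*
$$Q\in F^+,\qquad g^{-1}P\in F^-,\qquad g(\{P\}\cup F^-)=\{P\}\cup F^+ .$$

*Proof.* Use (1), where now $q<p+1$. A successor of $P$ that is later than $Q$ and crosses $B$ has endpoints in $(1,q)$ and $(w,w+1)$. It is disjoint from the successor $gB$, so it separates $Q$ from $gB$. This is impossible. Thus $Q\in F^+$, and symmetrically $g^{-1}P\in F^-$.

By Lemma 2(a), every clique with cell $(P,Q)$ gives a chain across $\{P,B\}$ and a chain across $\{Q,gB\}$. Of two disjoint lines crossing $P$ and $Q$, the one later along $P$ is earlier along $Q$. So the clique giving the last chain across $\{P,B\}$ also gives the first chain across $\{Q,gB\}$. ∎

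Call a strip $\{P,B\}$ *double* if $B$ is a terminal left block of a cell $(P,Q)$ and $P$ is a terminal left block of a cell $(B,Y)$. Such a strip is antiparallel.

**Proposition 7.** *Under (H), for a suitable choice of orientations, there is a double strip.*

*Proof.* Take a reversing cell $(P,Q)$ of largest angle and a block $B$, which we may assume is on the left. By Lemma 2(b,c), it is terminal and $S=\{P,B\}$ is antiparallel. Use the notation of Lemma 6. Let $Y$ be the first entry of $F^-$ and $Z$ the last entry of $F^+$. By Lemma 5, the cells $(B,Y)$ and $(Z,B)$ are reversing.

Suppose one of them has a left block. By Lemma 1(d), the corresponding strip at $B$ is $S$. The block is terminal, since otherwise Lemma 2(a) would give a chain across $S$ beyond $F^-$ or $F^+$. Hence $S$ is double.

We may therefore assume that both cells have right blocks.

**Case $n\le3$.** We derive a contradiction by counting.

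The *fan* of a strip $T$ is the set of first entries of chains across it. Write $|T|$ for its size. The fan is an interval in the ordered set of successors of either side. To see this, take the entrywise median of a given chain with the first and last chains across $T$.

Let $M$ be the number of orbits of cells. This is also the number of successors of a line modulo its stabilizer. A strip, one of its sides $A$, and a line $R$ in its fan determine the orbit of the cell $(A,R)$, with a label *left* or *right* recording where the strip lies. By Lemma 1(d), and because strips have trivial stabilizers, this assignment is injective on orbits. So each label is used at most $M$ times, and $S$ uses the label *left* $2|S|$ times.

Let $T$ be a strip on the right of some line. If $T$ is parallel, then $2|S|+|T|\le M$. If it is antiparallel, then $2|T|\le M$. In both cases,
$$|S|+|T|\le M. \tag{2}$$

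We now find a line $D$ with successors $Y_0<R\le Q_1$ such that:

- $(D,Y_0)$ is a translate of $(B,Y)$, and $(D,Q_1)$ is a translate of $(B,Q)$;
- each of the intervals $[Y_0,R]$ and $[R,Q_1]$ lies in the fan of a strip on the right of $D$.

For $n=3$, Lemma 6 gives $Z=gY$. Put $D=Z$ and $R=P$. The right block of $(gB,D)$ gives a strip on the right of $D$. Its fan contains $P$, by the clique $\{P,gB,D\}$. It also contains the image $Y_0$ of $D$ under the holonomy. The line $Y_0$ is disjoint from $gB$ and earlier, whereas $P$ crosses $gB$. Hence $Y_0<P$.

Next, the right block of $(D,B)$, with holonomy $f$, gives a fan containing $B$ and $Q_1=f^{-1}Q$. The line $Q_1$ crosses $f^{-1}D$, which is disjoint from $B$ and later. So $Q_1>B$. As $B$ immediately precedes $P$, we have $Q_1\ge P$.

For $n=2$, we have $Y=g^{-1}P$ and $Z=Q$. Put $D=P$ and $R=Q$. The right blocks of $(gB,P)$ and $(P,g^{-1}B)$ give fans containing nontrivial intervals $[Y_0,gB]$ and $[g^{-1}B,Q_1]$, with $Y_0,Q_1$ of the required types. The lines strictly between $g^{-1}B$ and $gB$ form the fan of $S$. Neither $Y_0$ nor $Q_1$ lies in it. Otherwise an element taking $B$ to $P$ would preserve $S$, by Lemma 1(d). Hence $Y_0<Q<Q_1$.

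In both cases, the two strips on the right of $D$ coincide by Lemma 1(d). Call this strip $T$. Along $B$, the fan of $S$ starts at $Q$ and ends at $Y$. So the number of steps from $Y_0$ to $Q_1$ is positive and congruent to $1-|S|$ modulo $M$. Therefore $|T|\ge M-|S|+2$, contradicting (2).

**Case $n\ge4$.** Let $W$ be the right block of $(Z,B)$. In the coordinates (1), $Z$ runs from $(0,1)$ to $(w,w+1)$, and the endpoints of $W$ lie outside its interval. By Lemma 2(a), $W$ crosses $B$ and all other entries of $F^+$, including $Q$. So its endpoints lie in $(0,1)$ and $(w,w+1)$, and it crosses $P$. Thus the strip $T=\{Z,W\}$ has an incoherent chain across it, containing $(P,Q)$.

We keep $T$ and now reuse the other letters. For each $i$, number the $i$-th entries of the chains across $T$ consecutively along $T$. The *rank* of a chain is the sum of the numbers of its entries. Call an incoherent chain of least rank *minimal*.

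Take a minimal chain, a reversing cell in it, and a block. Name the lines of the cell $P,Q$, in either order, so that Lemma 2(a) replaces $P$ by an earlier line $B$ and $Q$ by a later line $gB$. The first replacement lowers the rank, so it gives a coherent chain. Hence $\{P,B\}$ is antiparallel, and $P$ is the only entry crossing $T$ in its direction. Call $P$ the *odd entry*. It is determined by the chain, because $n-1\ge3$. We have shown that every block in a minimal chain moves the odd entry earlier.

Every such block is terminal. Otherwise, making both replacements gives another minimal chain, with odd entry $gB$. A block of the cell formed by $B$ and $gB$ must then move $gB$ earlier, towards $Q$. This contradicts Lemma 2(b).

The odd entry is at an end of the chain. Otherwise there are reversing cells $(Q',P)$ and $(P,Q)$ with terminal blocks, which use the same strip at $P$ by Lemma 1(d). Lemma 6 then gives $Q'=g^{-1}P$. But this line does not cross $Q$.

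Choose orientations so that the chain is $(P,Q,D,\dots)$ and $B$ is a left block. In the chain $(P,gB,D,\dots)$, the cell $(gB,D)$ is reversing. Consider a block of it. If this moved $D$ to an earlier line $D'$, Lemma 1(c) would give the incoherent chain $(P,Q,D',\dots)$ of smaller rank. So it moves $gB$ earlier, necessarily to $Q$, and moves $D$ to a later line $D''$.

Suppose this block is not terminal. Then $(Q,D'')$ is a reversing cell of the chain $(P,Q,D'',\dots)$. By Lemma 2(b), a block of that cell moves $Q$ to an earlier line $Q''$. Lemma 1(c) gives the chain $(P,Q'',D,\dots)$. This has smaller rank, and it is incoherent because $P$ and $D$ cross $T$ in opposite directions.

So the block is terminal. Translating it by $g^{-1}$ shows that $\{P,B\}$ is double. ∎

## 5. A shorter curve in the rigid case

Assume (H), and let $\{P,B\}$ be a double strip, with holonomies $g$ for $P$ and $g'$ for $B$. We construct a shorter primitive curve $\gamma^*$ with $i(\gamma^*)\ge N-1$.

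### 5.1. A spiral of lines

Put $m=n-1$. Write $F^+=(L_m,\dots,L_1)$ and $F^-=(A_m,\dots,A_1)$. Set $L_0=P$, $L_{m+1}=A_0=B$ and $L_{-1}=gB$. Applying Lemma 6 to both sides of the strip gives
$$gL_0=L_m,\qquad gA_i=L_{i-1}\ \ (0\le i\le m),\qquad g'L_i=A_{i-1}\ \ (1\le i\le m+1).$$
So $a=(gg')^{-1}$ satisfies $aL_j=L_{j+2}$ for $-1\le j\le m-1$. Use this rule to define $L_j$ for all $j\in\mathbb Z$. Each of the following holds for two consecutive values of $j$, hence for all $j$.

- $L_{j+m},\dots,L_j$ is a clique in cyclic order, and its only reversing cell is $(L_j,L_{j+m})$.
- $S_j=\{L_{j-m-1},L_j\}$ is a strip lying on the left of both its sides.

We call $L_{j-m-1}$ and $L_j$ the *lower* and *upper* sides of $S_j$. Shifting all indices by one gives the same situation, with $g'$ in place of $g$.

Let $J_j$ be the boundary arc on the right of $L_j$. Lift it to an interval $(x_j,y_j)$ of a clockwise angular coordinate. The two properties give
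$$x_j<x_{j+1},\qquad x_{j+m}<y_j<x_{j+m+1},\qquad y_{j+m+1}<x_j+2\pi .$$
In particular $x_{j+3}<x_j+2\pi$. So the lift of $a$ taking $x_j$ to $x_{j+2}$ has translation number in $[0,4\pi/3]$. This number is $0$, since $a$ has a fixed point on $\partial\mathbb H$.

Thus $\Omega=\bigcup J_j$ is a component of $\partial\mathbb H\setminus\operatorname{Fix}(a)$. Identify it with $\mathbb R$ so that
$$J_j=(j,\ j+m+\tfrac12).$$
Each $L_j$ runs in the decreasing direction.

**Lemma 8.** *Every line other than the $L_j$ has both endpoints in some $J_j$.*

*Proof.* First suppose the line has an endpoint in $\Omega$. Call its endpoints $y<z$, with $z=\infty$ if the second is outside $\Omega$.

If $j<y<j+\frac12$, then $z<j+m+\frac12$, because the line does not split $(L_{j-m},L_j)$.

If $j-\frac12<y<j$, then $z<j+m+\frac12$, because the line does not separate the sides of $S_j$. Then $z<j+m-\frac12$, because it does not split $(L_j,L_{j-1})$.

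Since the union of all lines is connected, it follows that every line has an endpoint in $\Omega$. ∎

### 5.2. Edges

Fix an endpoint $\xi$ of $\Omega$ and call its $\Gamma$-translates *vertices*. Every other vertex lies in $\Omega$, since vertices are limits of endpoints of lines and no element reverses an axis. We call the $L_j$ the *top lines* at $\xi$.

The strip $S_j$ has two ends on $\partial\mathbb H$: the *gap* $(j-\frac12,j)$ and an arc containing $\xi$. The element $g$ maps $S_{m+1}$ to $S_m$. It exchanges upper and lower sides, and hence exchanges the two kinds of end.

By Lemma 8, the stabilizer of $\xi$ shifts the indices of the top lines. An odd shift, combined with $g$ and a power of $a$, would exchange the sides of a strip. So the stabilizer is $\langle a\rangle$.

Put $\xi_m=g\xi$, $\xi_{m+1}=g^{-1}\xi$ and $\xi_{j+2}=a\xi_j$. Then $\xi_j$ lies in the gap of $S_j$. Let $e_j$ be the geodesic from $\xi$ to $\xi_j$. Its *sides* are those of $S_j$. Since $ge_{m+1}$ is $e_m$ reversed, all the $e_j$ lie in one $\Gamma$-orbit, whose members we call *edges*. Orient the edges equivariantly. The edges at $\xi$ are exactly the $e_j$, and they point alternately in and out. We transport all these notions to the other vertices by $\Gamma$.

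**Lemma 9.**

(a) *An edge not ending at $\xi$ has both endpoints in some $J_j$. So it crosses at most $m$ consecutive edges at $\xi$.*

(b) *A line or edge crossing an edge $e$ crosses both sides of $e$. So if two edges cross, each side of one crosses each side of the other.*

(c) *Each component of the graph of vertices and edges is a tree, and edges of the same tree do not cross.*

(d) *The edges having a given line $L$ as a side form a bi-infinite path, the path of $L$. Its vertices are those at which $L$ is top. They lie in order on the left of $L$ and converge to its endpoints.*

(e) *$m$ is odd.*

*Proof.* (a) The point $\xi$ lies outside at least one end of the strip of the given edge. Say it lies outside the end that is a gap at the endpoint $\eta$. Some top line at $\eta$ cuts off an arc that contains $\xi$ and avoids this gap. That line separates $\xi$ from the edge. Now apply Lemma 8.

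(b) A line or edge crossing $e_j$ has both endpoints in the closure of some $J_i$ containing $\xi_j$. They therefore avoid the end of $S_j$ containing $\xi$. The same argument at $\xi_j$ shows that they avoid the other end.

(c) Let $U,V$ be the half-planes bounded by $e_{m+1}$ and containing $e_m,e_{m+2}$ respectively. The edge $e_{m+1}$ joins consecutive points of the $g$-orbit of $\xi$, and also of its $ag$-orbit. These orbits are monotone on the circle. So $g^kV\subset U$ and $(ag)^kU\subset V$ for $k\ne0$. By ping-pong, $a$ and $g$ generate a free group freely, and its translates of $e_{m+1}$ do not cross. These translates form the component containing $\xi$. A cycle in it would give a relation between $a$ and $g$.

(d) The line $L_j$ is a side of exactly two edges at $\xi$, namely $e_j$ and $e_{j+m+1}$. Their other endpoints lie on opposite sides of $\xi$ in the left arc of $L_j$. Continuing gives a monotone path. There are only two orbits of pairs consisting of a vertex and a top line there, so the path is periodic. Any other vertex on the left of $L$ is separated from $L$ by an edge, hence by a line, by (a). So $L$ is not top there.

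(e) If $m$ were even, each line would run with the orientation of all edges of its path, or against all of them. The two sides of an edge would be of different kinds, although $\Gamma$ is transitive on lines. ∎

### 5.3. The curve $\gamma^*$

Let $\mathcal R_\xi$ be the region on the left of all the $L_j$. Its translates at distinct vertices are disjoint, and it meets no edges other than the $e_j$. Let $\iota$ be the number of orbits of crossing pairs of edges. It is finite, because the part of an edge outside these regions is compact.

Replace every edge by two close parallel copies. Inside $\mathcal R_\xi$, join the upper copy of $e_j$ to the lower copy of $e_{j+m+1}$, using arcs that cross minimally. Do this equivariantly. The resulting curves follow the paths of the lines, so they project to a curve homotopic to $\gamma$. Counting its double points gives
$$N\le4\iota+2m. \tag{3}$$

To define $\gamma^*$, make two changes. Join the upper copy of $e_j$ to the lower copy of $e_{j+m}$, and let the two copies of each edge cross once. Call the resulting curves in $\mathbb H$ *zigzags*. At successive vertices, a zigzag changes the edge index alternately by $+m$ and $-m$. Since $m$ is odd, the zigzags form one orbit. They project to a closed curve $\gamma^*$ with
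$$4\iota+2(m-1)+1=4\iota+2m-1 \tag{4}$$
double points.

**Lemma 10.** $\ell(\gamma^*)<\ell(\gamma)$.

*Proof.* Mark on $L_j$ its crossings with $L_{j+m}$ and $L_{j-m}$, and do the same at every vertex. On each line the marks occur in the order of the vertices of its path. Indeed $L_{j+m}$ and $L_{j-m}$ are disjoint, $g^{-1}P$ precedes $Q=L_m$ along $P$ and is disjoint from it, and the analogous statement holds along $B$.

The marks therefore cut each line into alternating *arches* and *links*. An arch joins the two marks of one vertex, and a link joins marks of consecutive vertices.

Travel along a zigzag in either direction. When it passes $\xi$ from $e_j$ to $e_{j+m}$, select the line $L_{j-1}$. When it passes from $e_{j+m}$ to $e_j$, select $L_j$. The line selected at the previous vertex is then $L_{j-m-1}$ or $L_{j+m}$ respectively. So consecutive selected lines cross at a mark. They form a periodic broken geodesic representing $\gamma^*$, each segment of which is an arch followed by a link.

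The two directions of travel give two such closed curves. Together they pair each arch of $\gamma$ once with each of its adjacent links. Their total length is therefore $2\ell(\gamma)$. Both have corners, so $2\ell(\gamma^*)<2\ell(\gamma)$. ∎

### 5.4. The curve $\gamma^*$ is primitive and in minimal position

Let $L$ be top at $\eta$. Exactly $m$ edges at $\eta$ cross $L$. Call a line $W\ne L$ *deep* for $(\eta,L)$ if it crosses all of them. By Lemma 8, it then lies on the right of $L$.

**Lemma 11.** *Let $W$ be a line disjoint from $L$, and let $R,R'$ cross both. Suppose every line crossing $L$ and one of $R,R'$ crosses $W$. If a vertex $\eta$ of the path of $L$ lies between the endpoints of $R$ and $R'$ on the left of $L$, then $W$ is deep for $(\eta,L)$.*

*Proof.* The line $W$ is on the right of $L$, since otherwise it would separate $\eta$ from $L$. Suppose an edge at $\eta$ crosses $L$ but not $W$. Then it crosses $R$ or $R'$. By Lemma 9(b) and the hypothesis, both its sides cross $W$. Then the edge crosses $W$ after all. ∎

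**Lemma 12.** *If $\iota>0$, there are no deep lines.*

*Proof.* Otherwise, after shifting indices, there is a deep line for $(\xi,L_0)$. Every such line crosses $e_1,\dots,e_m$. So it forms a clique with $L_1,\dots,L_m$, and also with $L_{-m},\dots,L_{-1}$. The deep lines are therefore nested. Let $E=[y,z]$ be the outermost. Then $\{L_0,E\}$ is a strip, $0<y<\frac12$ and $m<z<m+\frac12$.

*The strip is antiparallel.* Otherwise $\xi$ lies on the left of $E$, and an edge of the path of $E$ separates them. This edge crosses $e_1,\dots,e_m$, and so does its other side. By the choice of $E$, that side is $L_0$. But $E$ lies on the right of $L_0$, whereas the strip of an edge lies on the left of both its sides.

So $E$ runs from $y$ to $z$, and the cells $(E,L_{-1})$ and $(L_1,E)$ are reversing.

*Neither cell has a left block.* By symmetry, consider $(E,L_{-1})$. A left block gives a translate $(L_{-1},R)$ of this cell, with $R$ disjoint from $E$ and later along $L_{-1}$. It also gives a line on the left of $L_{-1}$ crossing $E$ and $R$. By Lemma 8, the interval of that line lies beyond the upper end of $J_{-1}$. So $R$ has one endpoint below $y$ and one above $z$. Hence $R=L_0$.

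If $m>1$, this is impossible, since $L_1$ splits $(L_{-1},L_0)$. If $m=1$, the paths of $E$ and $L_{-1}$ lie in the same tree, because those of $L_{-1}$ and $L_0$ do. As $E$ crosses $e_1$, it must then be top at $\xi_1$. Lemma 8 at $\xi$ and at $\xi_1$ shows that any further line crossing $e_1$ separates $L_0$ from $E$. So there is none. But $\iota>0$ gives an edge of another tree crossing $e_1$, whose sides are two such lines.

*Conclusion.* By (H), both cells have right blocks. By Lemma 1(d), both use the strip $\{E,L_0\}$. Thus there are $f,f'\in\Gamma$ with $fL_{-1}=f'L_1=E$ such that, along $E$, the line $R=fE$ is later than $L_{-1}$ and $R'=f'E$ is earlier than $L_1$. By Lemma 2(a), $R$ and $R'$ satisfy the hypothesis of Lemma 11 with $L=E$ and $W=L_0$.

The left endpoint of $R'$ precedes that of $R$. For $m>1$ this holds because $1<m-\frac12$. For $m=1$ it holds because no line separates $L_{-1}$ from $L_1$.

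Moreover, $R$ and $R'$ cross the edges $fe_m$ and $f'e_1$ of the path of $E$. Since $m$ is odd, $E$ runs with one of these edges and against the other, so they are distinct. The line $E$ enters $fe_m$ at the vertex $\eta=f\xi_m$. So $\eta$ lies between the left endpoints of $R'$ and $R$.

By Lemma 11, $L_0$ is deep for $(\eta,E)$. It is the outermost such line, since $\{E,L_0\}$ is a strip. The element $fga^{(m+1)/2}$ takes $(\xi,L_0)$ to $(\eta,E)$. It therefore takes $E$ to $L_0$, and so exchanges two lines. This is impossible. ∎

**Lemma 13.** *There are no two nonempty families of edges, each consecutive at a vertex, with $n$ edges in total, such that every edge of one family crosses every edge of the other.*

*Proof.* Suppose there are. Then $\iota>0$. In each family choose either all lower sides or all upper sides. By Lemma 9(b), this gives a clique. Of its cells, $n-2$ are translates of cells $(L_{j+1},L_j)$. The other two join the families, and the edges involved in them do not depend on the choice of sides.

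Temporarily orient each line of the clique in the direction of its edge. Since edges alternate at a vertex, the $n-2$ cells within the families become reversing. As $n$ is even, Lemma 1(b) shows that one of the two remaining cells is not reversing.

Restore the original orientations. By switching sides in one family if necessary, make this cell reversing. We obtain a reversing cell $(P,Q)$ whose lines are sides of crossing edges $e,e'$. Exactly one of $P,Q$ runs with the orientation of its edge.

By (H) this cell has a block $W$, with holonomy $f$. The lines $Q$ and $f^{-1}P$ cross the edges $e$ and $f^{-1}e'$ of the path of $P$. These edges are distinct, because $P$ runs with exactly one of them. So a vertex of the path lies between the left endpoints of $Q$ and $f^{-1}P$. By Lemmas 2(a) and 11, $W$ is deep. This contradicts Lemma 12. ∎

**Proposition 14.** *The curve $\gamma^*$ is primitive and $i(\gamma^*)\ge N-1$.*

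*Proof.* Zigzags are embedded by Lemma 9(c). We show that any two cross at most once. Two zigzags in the same tree share at most one vertex or one edge, and the claim is then clear.

Suppose two zigzags in different trees cross twice. Then they bound an embedded bigon. At a turn on its boundary, the bigon lies in the sector between the two edges, since the other side of the turn leads to infinity inside a translate of $\mathcal R_\xi$. Consecutive turns of a zigzag have their sectors on opposite sides. So each side of the bigon has at most one turn.

There must be a turn. If there is exactly one, then up to translation some edge crosses both $e_j$ and $e_{j+m}$. This contradicts Lemma 9(a).

Otherwise the edges bound a convex quadrilateral with opposite ideal vertices $\xi,\eta$. Counting its sides, each of these two angles contains $m+1=n$ edges. The diagonal $\xi\eta$ is not an edge, so at least $n$ of these $2n$ edges lie on one side of it. On that side, each of the edges from $\xi$ crosses each of those from $\eta$. This contradicts Lemma 13.

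A proper power has two lifts that cross infinitely often, so $\gamma^*$ is primitive. Lifts that cross exactly once have crossing axes, so every double point is essential. Now (3) and (4) give $i(\gamma^*)\ge N-1$. ∎

## 6. Proof of Theorem A

If (H) fails, apply Proposition 4. The smoothing has length $\ell(\gamma)$ and has corners, so its geodesic is strictly shorter. If (H) holds, apply Proposition 7, Lemma 10 and Proposition 14. In both cases we obtain a strictly shorter primitive class with at least $N-1$ self-intersections.

Both length comparisons use only which lifts of $\gamma$ cross, and the order in which a lift meets pairwise disjoint lifts. These data depend only on the homotopy class. So the same comparisons hold in every complete hyperbolic metric. They also hold in every Riemannian metric on a closed surface, because the lifts of a shortest primitive curve are embedded and meet pairwise at most once, transversally [6].

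Repeat the construction as long as the self-intersection number is at least $N$. Since $\Gamma$ is finitely generated, $\mathbb H/\Gamma$ has only finitely many closed geodesics shorter than $\gamma$, so the process stops. Each step lowers the self-intersection number by at most one. The final class therefore has exactly $N-1$ self-intersections. ∎

Corollary B follows by applying Theorem A to a shortest curve with $N>k$ self-intersections.

## References

1. M. Arenas and M. Neumann-Coto, *Taut smoothings of arcs and curves*, arXiv:2402.06623.
2. A. Basmajian, *The stable neighborhood theorem and lengths of closed geodesics*, Proc. Amer. Math. Soc. 119 (1993), 217–224.
3. P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992, Theorem 4.2.4.
4. C. Chen, *Shortest $k$-geodesics on hyperbolic surfaces*, arXiv:2511.21993.
5. V. Erlandsson and H. Parlier, *Short closed geodesics with self-intersections*, Math. Proc. Cambridge Philos. Soc. 169 (2020), 623–638.
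6. M. Freedman, J. Hass and P. Scott, *Closed geodesics on surfaces*, Bull. London Math. Soc. 14 (1982), 385–391.
7. J. Hass and P. Scott, *Intersections of curves on surfaces*, Israel J. Math. 51 (1985), 90–120.
8. H. Parlier, *Smoothing curves carefully*, arXiv:2308.10271.
9. H. Vo, *Short closed geodesics on cusped hyperbolic surfaces*, Pacific J. Math. 318 (2022), 127–151.
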